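# Semisimplicial types are not definable in homotopy type theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each numeral n one can write down the type SST_n of n-truncated semisimplicial types. We prove that no function ℕ → 𝒰 definable in homotopy type theory takes these types as its values, even if the axiom of choice is assumed. We also prove that no closed type classifies internal (∞,1)-categories in all ∞-toposes. The proof constructs, for each n, an autoequivalence of an ∞-topos that fixes all diagrams of dimension less than n but moves an n-truncated semisimplicial object. An ultraproduct argument shows that a given closed type can detect only finitely many of these autoequivalences.

## 1. Introduction

In his study of module categories in homotopy type theory, Flaten [Fl, §2] notes that it is unknown whether current approaches to ∞-category theory can be represented in that theory at all. He shows that the internal 1-category of modules represents the expected presheaf in every ∞-topos. We show that no such representability theorem holds for the type of ∞-categories.

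The standard test case is the following. Let SST_n be the type of tuples (X₀, …, X_n), where

- X₀ : 𝒰₀,
- X₁ : X₀ → X₀ → 𝒰₀,
- X₂ : Π_{x,y,z} X₁(x,y) → X₁(y,z) → X₁(x,z) → 𝒰₀,

and in general X_j is a family over the type of boundaries of j-simplices. Voevodsky and others asked in 2012–13 whether there is a term S : ℕ → 𝒰₁ with S(n) ≃ SST_n for every numeral n.

### Previous results

Semisimplicial types can be defined using uniqueness of identity proofs [He]. They can also be defined in extended theories: Voevodsky's HTS and two-level type theory [ACK], and displayed type theory [KS]. Buchholtz [Bu] surveys the problem and its relation to (∞,1)-categories. For ordinary homotopy type theory a negative answer has been widely expected, but the problem was still reported open in October 2026 [Al].

### New results

By **HoTT** we mean Martin-Löf type theory with:

- Π, Σ and 1 (with their η-rules), and identity types;
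- 0, +, ℕ, W-types and homotopy pushouts;
- a cumulative hierarchy 𝒰₀ : 𝒰₁ : ⋯ closed under all these formers;
- function extensionality and univalence.

As in [UF], computation rules are judgmental for point constructors and typal for path constructors. Truncations and quotients are definable [Ri]. **AC** is the axiom of choice of [UF, §3.8]. It implies excluded middle and propositional resizing.

**Theorem A.** *Let A be a closed type of HoTT + AC. For all but finitely many n, there are no closed terms of HoTT + AC giving a subtype of A and a surjection from it onto ‖SST_n‖₀.*

*If A is a closed type of HoTT, then for all but finitely many n, HoTT does not prove even the mere existence of such data.*

**Corollary B.** *There is no closed term S : ℕ → 𝒰_i of HoTT + AC such that S(n) ≃ SST_n has a closed term for infinitely many numerals n.*

Indeed, each S(n) is a subtype of A = Σ_{m:ℕ} S(m). The corollary assumes nothing about face maps or about compatibility between different n.

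**Theorem C.** *No closed type of HoTT + AC is interpreted, in every ∞-topos satisfying AC, as a classifier of small complete Segal objects. The same holds for simplicial objects and for semisimplicial objects.*

Of a classifier we use only that it carries a family from which every small family, over any base, is obtained by pullback.

We do not treat higher inductive types beyond those constructible in the theory above. Our toposes are not hypercomplete, so we make no claim about the extension by Whitehead's principle.

### Method and conventions

Section 2 constructs the autoequivalences from a cohomology class on an uncountable simplex whose existence follows from a theorem of Pierce [Pi].

Sections 3 and 4 show that the interpretation of a closed type is invariant under equivalences between ultraproducts of ∞-toposes. This is related to the recent internal language theorems [Ma, Pe] for Σ, Π, identity types and universes. We need inductive types with judgmental computation rules, so we give a direct proof. It uses gluing [Sh15] and the treatment of equivalences as relations [TTS]. The idea of turning approximate equivalences into an equivalence of ultraproducts is borrowed from [BSS]. Section 5 combines the two parts.

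We work in ZFC with arbitrarily large inaccessible cardinals and enlarge the ambient universe when necessary. ∞-categories are quasicategories, and 𝒮 is the ∞-category of spaces.

## 2. An autoequivalence that is invisible below dimension n

Fix n ≥ 2. Let 𝔽 = 𝔽₂, and let 𝒟 be its derived ∞-category.

### 2.1. A cohomology class

For a linearly ordered set I, let Q be the poset of finite subsets of I, and let P ⊂ Q consist of the nonempty ones. For s ∈ Q put

P_s = {q ∈ P : q ⊂ s},  P^(n) = {q ∈ P : |q| ≤ n+1}.

For a functor L : P → Vect_𝔽, the derived limits H^*(P; L) are computed by the Čech complex C^j = ∏_{|q|=j+1} L(q). The same holds for P_s and P^(n).

**Lemma 2.1.** *There exist I, L and z ∈ H^n(P; L) such that*

1. *H^j(P_s; L) = 0 for all j > 0 and all finite s;*
2. *the restriction of z to P^(n) is nonzero.*

*Proof.* Pierce [Pi] proved that the free Boolean ring R on ℵ_n generators has global dimension n+1. So R has an ideal I of projective dimension n, and Ext^n_R(I, E) ≠ 0 for some module E.

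Order the set I linearly and put e_q = ∏_{a∈q} a. The Čech complex

⋯ → ⊕_{|q|=2} Re_q → ⊕_{|q|=1} Re_q → I → 0

is a projective resolution. Indeed, after localizing at a prime it is either zero or the augmented chain complex of a full simplex.

Put L(q) = Hom_R(Re_q, E). Then H^n(P; L) = Ext^n_R(I, E). Choose a nonzero class z. The Čech description shows that H^n(P; L) → H^n(P^(n); L) is injective, which gives (2).

The terms with q ⊂ s resolve the ideal generated by s. That ideal is generated by one idempotent and so is projective. This gives (1). ∎

Regard z as a map 𝟙 → L[n] in Fun(P, 𝒟), with its pointwise tensor product. Let 𝒱 be the ∞-category of pairs

(X ∈ Fun(P, 𝒟), φ : X → X ⊗ L[n]).

It is a pullback of presentable stable ∞-categories along colimit-preserving functors. Hence it is presentable and stable, with colimits and finite limits computed on X. It has the autoequivalence

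θ(X, φ) = (X, φ + X ⊗ z).

Let Fam(𝒱) be the ∞-category of spaces equipped with a local system of objects of 𝒱. By Hoyois [Ho], Fam(𝒱) is an ∞-topos whenever 𝒱 is presentable and stable. Finite limits are computed by taking the limit of the bases and then the limit of the pulled-back local systems. Colimits are computed by taking the colimit of the bases and then the colimit of the left Kan extensions.

For a simplicial set K, a diagram K → Fam(𝒱) amounts to a left fibration Y → K and a functor Y → 𝒱 (see [HTT, 3.2.2.13]). We write it as (Y, X, φ), where X : Y × P → 𝒟.

Call the diagram **split** if φ is null in Fun(Y × P, 𝒟). This property is invariant under equivalence of diagrams.

### 2.2. A topos of spaces with circle actions

Let (BS¹)^◁ be BS¹ with an initial object adjoined. Let 𝒥 ⊂ ∏_{a∈I} (BS¹)^◁ be the full subcategory of families that are initial in all but finitely many coordinates. A base point of BS¹ gives an essentially surjective functor ι : Q → 𝒥.

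Since Q is directed, the functor

p : Fun(𝒥, 𝒮) → 𝒮,  pB = colim_{s∈Q} B(ιs)

preserves colimits and finite limits. Let ℬ be the localization of Fun(𝒥, 𝒮) at the maps inverted by p. This localization is accessible and left exact [HTT, 5.5.4.16 and 6.2.1.1]. So ℬ is an ∞-topos, and p descends to it.

For each a ∈ I, the a-th circle acts on ι and hence on p. For b ∈ pB, let t_a(b) ∈ π₁(pB, b) be the class of the orbit of b. Let O(s) ∈ ℬ be the image of the corepresentable functor Map(ιs, −).

**Lemma 2.2.**

1. *Maps in ℬ preserve the classes t_a(b). For each b, all but finitely many of them are trivial.*
2. *We have pO(s) = (S¹)^s, with projections as transition maps. For a ∈ s, the a-th circle acts by translation in coordinate a.*
3. *Every object of ℬ is covered by objects O(s). Every effective epimorphism between 0-truncated objects of ℬ/O(s) has a section.*

*Proof.* (1) The actions are natural. A point b comes from some B(ιs), on which the circles with a ∉ s act trivially.

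(2) The space Map(ιs, ιs′) is (S¹)^s if s ⊂ s′ and is empty otherwise.

(3) Corepresentables generate under colimits. Every 0-truncated object over O(s) is the localization of a 0-truncated object over Map(ιs, −), and the same holds for maps between them. Such an object is a functor G : 𝒥_{ιs/} → Set. The homotopy category of 𝒥_{ιs/} is the directed poset of finite subsets of I∖s. Hence the natural map from G to the constant functor on colim G is inverted by p.

So every map between 0-truncated objects of ℬ/O(s) is the product of O(s) with a map of sets. If it is an effective epimorphism, applying p shows that the map of sets is surjective. It therefore splits. ∎

### 2.3. The topos 𝓔

An object of ℬ ×_𝒮 Fam(𝒱) is a triple (B, X, φ) with X : pB × P → 𝒟. Let 𝓔 be the full subcategory defined by the condition

(∗) t_a(b) − 1 acts invertibly on X(b, q) whenever a ∈ q.

This condition does not involve φ. So θ induces an autoequivalence Θ of 𝓔 lying over the identity of ℬ.

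**Lemma 2.3.** *𝓔 is an ∞-topos. Its projections to ℬ and Fam(𝒱) preserve colimits and finite limits. It has the following property:*

(C) *Every object is covered by objects Γ such that all effective epimorphisms between 0-truncated objects over Γ split.*

*Proof.* The pullback ℬ ×_𝒮 Fam(𝒱) is an ∞-topos whose projections preserve colimits and finite limits [HTT, 6.3.2.3].

Fix a ∈ q. Take the left Kan extension of X(−, q) along the quotient pB → (pB)_{hS¹} by the a-th circle. This defines a colimit-preserving functor to Fam(𝒟). The value of the extension at the image of b is the cofibre of t_a(b) − 1.

Thus (∗) says that all these functors land in the subcategory 𝒮 ⊂ Fam(𝒟) of zero local systems. It follows that 𝓔 is presentable and closed under colimits. It is closed under finite limits, because (∗) is preserved by pullback of local systems and by finite limits in 𝒟. It therefore inherits the Giraud axioms.

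A truncated map in a stable ∞-category is an equivalence. Taking iterated diagonals, we see that the truncated objects over (B, X, φ) are just the truncated objects over B, equipped with the pulled-back local system. This applies in particular to subobjects, so effective epimorphisms are detected in ℬ. Now (C) follows from Lemma 2.2(3), with Γ = (O(s), 0, 0). ∎

Define χ : Q^op × P → Vect_𝔽 by χ(s, q) = 𝔽 if q ⊂ s, and χ(s, q) = 0 otherwise. It is a quotient of the constant functor 𝟙.

**Proposition 2.4.** *Let K be a simplicial set of dimension less than n, of any size. For every D : K → 𝓔 there is an equivalence D ≃ ΘD lying over the identity in Fun(K, ℬ).*

*Proof.* Let (Y, X, φ) be the image of D in Fam(𝒱). It suffices to show that X ⊗ z is null.

For a vertex y of Y, put supp(y) = {a : t_a(y) ≠ 1}, computed in the fibre containing y. By Lemma 2.2(1), this set is finite and can only shrink along edges. So we obtain a map supp : Y → Q^op.

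A simplex of Y of dimension at least n lies over a degenerate simplex of K. Two consecutive vertices are then joined by an edge inside a fibre. Fibres are Kan complexes, so these two vertices have the same support. Hence supp factors through the skeleton K′ = sk_{n−1}(Q^op).

By (∗), X(y, q) = 0 unless q ⊂ supp(y). So X → X ⊗ supp^*χ is an equivalence. It is therefore enough to show that the composite

ζ : 𝟙 → L[n] → χ ⊗ L[n]

is null on K′ × P. Its class lies in

π₀ lim_{s∈K′} lim_{q∈P} χ(s,q) ⊗ L(q)[n].

The inner limit is computed by the Čech complex of P_s. By Lemma 2.1(1) it is G(s)[n], where G(s) = H⁰(P_s; L). The displayed group is thus H^n(K′; G). It vanishes because dim K′ < n. ∎

**Proposition 2.5.** *For each of the following kinds of object, there is an object Z of that kind in 𝓔 such that Z and ΘZ have inequivalent images in Fam(𝒱):*

- *n-truncated semisimplicial objects;*
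- *semisimplicial objects;*
- *complete Segal objects.*

*Proof.* We first define D : P^op → 𝓔 over the diagram s ↦ O(s). The associated left fibration Y → P^op has fibres Bℤ^s. It has a section given by the base points.

Put φ = 0. Put X(s, q) = 0 unless q ⊂ s, and in that case put

X(s, q) = 𝔽[t_a^{±1} : a ∈ s][(t_a − 1)^{−1} : a ∈ q].

The group ℤ^s acts by multiplication by the t_a. Enlarging q acts by localization, and shrinking s sets the omitted variables equal to 1. Condition (∗) holds, and D is split.

We claim that X ⊗ z is not null, even on the base-point section over (P^(n))^op.

On this section χ is a retract of X. The inclusion is given by 1. The retraction takes the constant term of the Laurent expansion in the variables t_a − 1. Both maps are natural in s and q. So if X ⊗ z were null, z would be null on the poset

Tw = {(s, q) ∈ (P^(n))^op × P^(n) : q ⊂ s}.

Restriction along the projection Tw → P^(n) preserves homotopy limits. Indeed, for each q₀, the subposet on which q ⊂ q₀ is contracted by

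(s, q) ≤ (s ∩ q₀, q) ≥ (q₀, q) ≤ (q₀, q₀).

So z would vanish on P^(n), contrary to Lemma 2.1(2). This proves the claim.

The order on I makes Z_j = ∐_{|s|=j+1} D(s) a semisimplicial object, with the same associated triple (Y, X, φ) as D. Thus Z is split, whereas ΘZ is not split even after restriction to degrees at most n. This gives the first two cases.

For the third, take the category of elements of D:

Z_j = ∐_{s₀ ⊃ ⋯ ⊃ s_j} D(s₀).

It is a left fibration over the nerve of a poset, hence a complete Segal object, and it is split. On its base-point section, the local system is the pullback of X along the first-vertex functor from the opposite of the category of simplices of P^op. That functor is a localization [Ci, §7.3], so restriction along it is fully faithful. By the claim, ΘZ is not split. ∎

## 3. Strict models

We interpret type theory by Voevodsky's method [KL, §1]. A **strict model** is a locally cartesian closed 1-category with a map Ũ → U, a chain of subobjects U₀ ⊂ U₁ ⊂ ⋯ ⊂ U_ω = U, and the following structure.

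- Each rule of each type former is given as an operation on its *generic context*, the object of all possible premises of the rule. These operations satisfy the judgmental equations.
- For i < ω, U_i is closed under the type-forming operations and has a code in U_{i+1}.
- The axioms have chosen terms.

Types over Γ are maps Γ → U, and substitution is precomposition. The resulting interpretation ⟦−⟧ is natural in structure-preserving functors.

We use the following results of Shulman [Sh19].

**(S1)** Every ∞-topos is presented by a *type-theoretic model topos*. This is in particular a Grothendieck 1-topos with a right proper, simplicially locally cartesian closed simplicial model structure whose cofibrations are the monomorphisms. Slices of these are again such. So are injective model categories of simplicial presheaves on small simplicial categories.

**(S2)** For each sufficiently large inaccessible κ, there is a univalent fibration with fibrant base that classifies the κ-small (relatively κ-presentable) fibrations. It is small with respect to any larger inaccessible. It satisfies *realignment*: a classification of a κ-small fibration over a subobject extends to the whole base (see also [GSS]). By Stenzel [St], it presents the classifier of relatively κ-compact maps.

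**(S3)** The inductive types in our list exist [LS], without any assertion that the universes are closed under them.

We now arrange closure and strict cumulativity. Both lemmas will be used again in Section 4.

Fix a type-theoretic model topos **N** and large inaccessibles κ₀ < κ₁ < ⋯ < κ_ω. We may assume that the corresponding universes form a chain V₀ ⊂ V₁ ⊂ ⋯ ⊂ V_ω = V. To arrange this, classify each universal family by the next. Factor the classifying map as a monomorphism followed by a trivial fibration, and pull back the larger universe. At ω, first classify the union of the chain by realignment.

A *filtered object* is a chain G₀ ⊂ G₁ ⊂ ⋯ ⊂ G_ω = G. Generic contexts are filtered by replacing V with V_i. A map to G is **tame** if it is κ_i-small over G_i for every i ≤ ω.

**Lemma 3.1.**

1. *A tame fibration is classified by a map G → V that carries each G_i into V_i.*
2. *A fibration X → G that is equivalent over each G_i to a κ_i-small fibration is equivalent to a tame one.*

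*Proof.* For (1), apply realignment successively along the G_i, and finally along ⋃_{i<ω} G_i ⊂ G.

For (2), consider the fibration over G with fibres Σ_{a:V_i}(El a ≃ X_g). By univalence it is trivial over G_i. Sections can therefore be extended in the same order. ∎

The point constructors of an inductive type form an algebra structure c : TX → X for a polynomial functor T. For pushouts, T is constant.

Call a type with the required constructors **inductive** if it satisfies the induction principle with typal computation rules. For pushouts, the path rule is stated after transport along the point rules. It thus reduces to the usual rule when these are reflexivity.

By [AGS, So], being inductive is a proposition, equivalent to homotopy-initiality. Consequently the type of inductive algebras in a univalent universe is a proposition.

The next lemma makes typal computation rules strict.

**Lemma 3.2.** *Let T be the polynomial endofunctor of* **N**/J *given by a diagram J ← B → A → J over G. Let X → J be a fibration with a T-algebra structure. There is a trivial fibration of T-algebras C → X with the following property, which persists under base change in G.*

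*Let E → C be a fibration of T-algebras, σ a section, and β : σ∘c_C ≃ c_E∘Tσ a homotopy over C. Then there are a section σ′ that is a strict algebra map and a homotopy h : σ ≃ σ′ over C. If T is constant, then h∘c_C = β.*

*If J, A, B and X are tame over G, then so is C.*

*Proof.* The algebra structure on X makes T act on **N**/X. Let Z ↣ Z⁺ be the partial map classifier in that topos. Since the cofibrations are the monomorphisms, Z → X is a trivial fibration exactly when Z → Z⁺ has a retraction.

Let C be initial among objects of **N**/X equipped with such a retraction and a T-algebra structure. It exists by the transfinite construction [Ke] for the accessible pointed endofunctor Z ↦ Z⁺ ⊔ TZ.

The construction commutes with base change, since base change preserves colimits, dependent products and partial map classifiers. Suppose the data are tame. Over a κ_i-presentable object mapping to G_i, the endofunctor preserves κ_i-presentable objects and is λ-accessible for some λ < κ_i. The construction therefore stops before stage κ_i, so C is tame.

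Every trivial fibration of T-algebras D → C has an algebra section. To see this, lift D ↣ D⁺ against D → C to obtain a retraction compatible with that of C, and apply initiality.

Now let D be the object of triples (x ∈ C, e ∈ E_x, a path σx ≃ e). The map D → E is a fibration. The map D → C is a trivial fibration, with a section j given by constant paths.

Polynomial functors preserve trivial fibrations. So Tj : TC → TD is a section of a trivial fibration, hence an acyclic cofibration. The homotopy β is a map TC → D, and it forms a commutative square with Tj, the composite TD → TE → E, and D → E.

A diagonal filler makes D a T-algebra for which D → E and D → C are algebra maps. An algebra section of D → C is the required pair (σ′, h). If T is constant, the algebra structure on D is β itself, which gives h∘c_C = β. ∎

A **topos model** is a strict model on a type-theoretic model topos in which identity types are path objects and each Ũ_i → U_i, for i ≤ ω, is a univalent fibration with fibrant base. A slice of a topos model, with the pulled-back structure, is again a topos model.

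**Proposition 3.3.** *Every ∞-topos is presented by a topos model in which U_i classifies the relatively κ_i-compact maps, for any sufficiently large inaccessibles κ₀ < ⋯ < κ_ω.*

*Proof.* Take U_i = V_i. The usual constructions of Σ, Π, 1 and path objects are tame over their generic contexts. Lemma 3.1(1) supplies their codes.

For an inductive former, (S3) gives an inductive algebra over the generic context G. Over a κ_i-compact object mapping to G_i, this homotopy-initial algebra is built from its parameters by dependent products and colimits of size less than κ_i. So it is relatively κ_i-compact over G_i.

Make it tame by Lemma 3.1(2), transfer the constructors, and replace it by the algebra C of Lemma 3.2. A path constructor lifts along C → X. The new algebra is equivalent to the old one, so it is still inductive.

Apply Lemma 3.2 in the generic context of the eliminator. This makes the point rules strict. For pushouts, h identifies (σ, β) with (σ′, refl), and we transport the path rule along this identification. ∎

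## 4. Invariance under equivalences of ultraproducts

Let 𝔲 be an ultrafilter. Ultraproducts of simplicial sets are taken degreewise. They preserve quasicategories, Kan fibrations, finite limits and equivalences of quasicategories. They commute with the homotopy coherent nerve, because each ℭ[Δ^m] is finitely presented.

Let **M**_n and **M**′_n be topos models presenting ∞-toposes 𝒳_n and 𝒳′_n. Write **M**, **M**′, 𝒳 and 𝒳′ for their ultraproducts. By Łoś's theorem, **M** and **M**′ are strict models. Call a map in them a fibration, or a trivial fibration, if 𝔲-almost all its components are. The simplicial categories of fibrant objects then present 𝒳 and 𝒳′.

**Theorem 4.1.** *Let Φ : 𝒳 → 𝒳′ be an equivalence. Suppose that, for each i ≤ ω, the maps Φ(Ũ_i → U_i) and Ũ′_i → U′_i are pullbacks of one another. Then Φ⟦A⟧ ≃ ⟦A⟧′ for every closed type A of HoTT. If all the models satisfy AC, the same holds for HoTT + AC.*

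The equivalence Φ need not be an ultraproduct of functors.

*Proof.* We build a strict model over **M** × **M**′ whose types are pairs of types together with an equivalence between them.

**Step 1: a common ambient model.** Put 𝒞 = ℭ[𝒳]. The counit and Φ give Dwyer–Kan equivalences v and v′ from 𝒞 to the fibrant objects of **M** and **M**′. Let **N** be the injective model category of simplicial presheaves on 𝒞, formed in a larger universe.

The bar resolution is a left Quillen functor from the injective to the projective model structure, and it is weakly equivalent to the identity. Let Cob be its right adjoint, and put

FX = Cob Map(v−, X),  F′X′ = Cob Map(v′−, X′).

These functors preserve finite limits, fibrations and trivial fibrations. On fibrant objects, F presents the Yoneda embedding of 𝒳, and F′ presents its composite with Φ⁻¹.

Strict dependent products of fibrations in **M** and **M**′ present ∞-categorical dependent products, by the simplicial adjunctions. The Yoneda embedding preserves dependent products. So F and F′ preserve dependent products and path objects up to equivalence, and hence preserve univalence.

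Choose universes V_i in **N** as in Section 3, with V₀ large enough to contain all values of F and F′. For the rest of the proof, tameness refers to these universes.

**Step 2: good objects.** Let **G** be the category of triples

**X** = (X, X′, X^• → H**X**),  where H**X** = FX × F′X′.

This is an Artin gluing along a left exact functor. It is locally cartesian closed, and its projections to **M** and **M**′ preserve that structure [CJ].

Call **X** *good* if X and X′ are fibrant, X^• → H**X** is a fibration, and both maps FX ← X^• → F′X′ are weak equivalences. A *good fibration* is a map **Y** → **X** of good objects for which Y → X, Y′ → X′ and

Y^• → X^• ×_{H**X**} H**Y**

are fibrations.

In the internal language of **N**, the last map is a family of relations R(y, y′) indexed by X^•. If **X** is good, then **Y** is good exactly when these relations are *bijective*. This means that all types Σ_y R(y, y′) and Σ_{y′} R(y, y′) are contractible.

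Good fibrations are closed under composition and under pullback to good objects. They are also closed under dependent products. The relation on a dependent product is

R_Π(f, f′) = Π_{a,a′} Π_{r:R_A(a,a′)} R_B(r; fa, f′a′).

By Step 1, we may let f′ range over all dependent functions in **N**. Then

Σ_{f′} R_Π(f, f′) ≃ Π_{a′} Σ_{b′} Π_{(a,r)} R_B(r; fa, b′).

The type of pairs (a, r) is contractible and R_B is bijective, so this type is contractible. The other side is symmetric.

We will use the following lifting principle.

**(L)** *If* **K** → **Γ** *is a good fibration and K → Γ is a proposition, then every pair of sections in* **M** *and* **M**′ *lifts to a section in* **G**.

Indeed, K → Γ has a section and so is a trivial fibration. By goodness and two-out-of-three, K^• → Γ^• ×_{H**Γ**} H**K** is a trivial fibration. All objects of **N** are cofibrant, so the lift exists.

**Step 3: universes.** Define **U**_i over (U_i, U′_i) by the relation

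U_i^•(A, A′) = Σ_{R : El A → El A′ → V_i} isBijective(R).

Its universal family carries the relation R. These objects form a chain of subobjects of **U** = **U**_ω.

By univalence of V_i, the type U_i^•(A, A′) is equivalent to El A ≃ El A′. The universes FU_i and F′U′_i are univalent, and by hypothesis they classify the same types. Hence U_i^• is bijective and **U**_i is good. For i < ω, the relation U_i^• is V_{i+1}-small. So **U**_i has a code in **U**_{i+1} lying over the given codes.

All generic contexts are now good. To lift a type-forming operation, it suffices to give a tame bijective relation between the two given types in its generic context. Lemma 3.1(1) then gives a code under which every **U**_i is closed. With Step 2, this handles 1, Σ and Π, including their equations.

**Step 4: identity types.** Let **A** → **U** be the universal family. The diagonal and the two reflexivity maps give a map

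A^• → (A^• ×_{U^•} A^•) ×_{H(**A** ×_{**U**} **A**)} (F Id × F′Id′).

Factor it by the mapping path construction over U^•, and call the middle object Id^•. This is a tame relation, and the resulting object is good by two-out-of-three.

The map A^• → Id^• is an acyclic cofibration and remains one after base change over U^•. So the two given J-eliminators lift in their generic context, with the strict computation rule.

By right properness, the part of Id^• lying over the pair of reflexivity paths is a path object for the relation of **A**. Thus a witness relating refl to refl is a path inside a fibre of that relation.

**Step 5: inductive types.** Let **Γ** be the generic context of parameters, and let X and X′ be the given inductive types. The type of inductive algebras in **U** is a good fibration over **Γ**, and its component in **M** is a proposition. By (L), the two given inductive algebras lift. We obtain a bijective relation

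X^• → J := Γ^• ×_{H**Γ**} (FX × F′X′),

together with lifts of the constructors.

A lift of the point constructors to a relation over J is an algebra structure for a polynomial endofunctor T of **N**/J with tame data. For W-types, for example, the input consists of related labels a, a′ and branch functions f, f′ that take related positions to related trees. The output relates sup(a, f) to sup(a′, f′).

A bijective relation between V₀-small types is equivalent to a V₀-small one. So we may take X^• to be tame, and then replace it by the algebra C of Lemma 3.2. A path constructor transfers along these fibrewise equivalences, since they induce equivalences on the relations of Step 4. This defines the type and its constructors in **G**.

Let s and s′ be the given eliminators. With reflexivity as their point computation paths, they prove that X and X′ are inductive. By (L), these proofs lift to the new algebra.

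Work in the generic context of the eliminator. Let E → C be the relation of the motive, evaluated at (sx, s′x′). Since s and s′ compute strictly, the methods make E → C a fibration of T-algebras. The lifted proof gives a section σ of E and, by the last paragraph of Step 4, a homotopy β as in Lemma 3.2.

That lemma gives a strict algebra section σ′. The triple (s, s′, σ′) is an eliminator in **G** with strict point rules.

For pushouts, the lifts of the two given path rules form a fibration over the pairs (σ, β). The homotopy h joins (σ, β) to (σ′, refl). So the path rule lifts for σ′ as well.

**Step 6: conclusion.** Function extensionality, univalence and AC are propositions, so their chosen terms lift by (L). Thus **G** is a strict model, and both projections preserve its structure.

The interpretation of A in **G** is a good object over (⟦A⟧, ⟦A⟧′). Hence F⟦A⟧ ≃ F′⟦A⟧′. The Yoneda lemma gives Φ⟦A⟧ ≃ ⟦A⟧′. ∎

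## 5. Proofs of the main theorems

For n ≥ 2, let (𝓔_n, Θ_n) be the pair constructed in Section 2. Define

𝒳_n = {(W ∈ 𝓔_n, α : Θ_nW ≃ W)},

𝒳′_n = {(W ∈ 𝓔_n, α : W ≃ W)} ≃ 𝓔_n/S¹.

These are ∞-toposes [HTT, 6.3.2.3]. In each case, the forgetful functor u to 𝓔_n is base change to the slice over (∐_ℤ 1, shift), and this object covers the terminal object.

It follows that u preserves and detects relative κ-compactness for large κ. It also follows that 𝒳_n and 𝒳′_n inherit property (C).

Property (C) implies AC. Indeed, let Y → X be an effective epimorphism of 0-truncated objects over any context. Its object of sections has a point over each member of a cover of that context, so it is merely inhabited.

Choose inaccessibles κ_i large enough for all n, and such that the objects of Proposition 2.5 are κ₀-small. Let **M**_n be any topos model of 𝒳_n whose universes classify the relatively κ_i-compact maps. Let **M**′_n be the slice over S¹ of such a model of 𝓔_n. In **M**′_n, every closed type is interpreted by an object of the form (W, id).

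For W ∈ 𝒳_n, let B ∈ ℬ be the base of uW, and put |W| = π₀(pB). Since Θ_n is the identity on bases, α induces a permutation of |W|. We call it the **monodromy** of W.

The functor |−| is equivariant for monodromy. It takes monomorphisms to injections and effective epimorphisms to surjections. It takes W → ‖W‖₀ to a bijection.

**Proposition 5.1.** *For every closed type A of HoTT + AC, the monodromy of ⟦A⟧ ∈ 𝒳_n is trivial for all but finitely many n.*

*Proof.* Suppose not. Choose a nonprincipal ultrafilter 𝔲 containing the set of exceptional n.

Apply Proposition 2.4 to the inclusion sk_{n−1}𝓔_n → 𝓔_n. This gives a natural equivalence η_n : id ≃ Θ_n on that skeleton, lying over the identity of the base topos.

Each fixed dimension is less than n for almost all n. So there is an equality of simplicial sets

∏_𝔲 sk_{n−1}𝓔_n = ∏_𝔲 𝓔_n.

The η_n therefore define a natural equivalence η : id ≃ ∏_𝔲 Θ_n on the whole ultraproduct. The constructions of 𝒳_n and 𝒳′_n commute with ultraproducts, so we obtain an equivalence

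Φ : ∏_𝔲 𝒳_n → ∏_𝔲 𝒳′_n,  (W, α) ↦ (W, α∘η_W).

On either side, a map is a pullback of the i-th universal family exactly when its image under u is relatively κ_i-compact for almost all n. Since Φ commutes with u, Theorem 4.1 applies.

Write ⟦A⟧ = (W_n, α_n) in 𝒳_n. The theorem says that (W, α∘η_W) is equivalent to an object whose automorphism is the identity. So α_n∘(η_n)_{W_n} ≃ id for almost all n. Since η_n lies over the identity of the base, the monodromy is trivial for almost all n. This contradicts the choice of 𝔲. ∎

**Proposition 5.2.** *Let W ∈ 𝒳_n carry a family of diagrams. Suppose that one of the diagrams Z of Proposition 2.5 occurs as its fibre at a point x : 1 → uW. Then W has nontrivial monodromy.*

*Proof.* The family lives in 𝒳_n, so its fibre at α∘Θ_n x is Θ_nZ.

Apply the left exact functor 𝓔_n → Fam(𝒱). The space of global points of an object of Fam(𝒱) is its base space. So if the monodromy fixed the class of x, the points x and α∘Θ_n x would become homotopic. Then Z and Θ_nZ would have equivalent images in Fam(𝒱), contrary to Proposition 2.5. ∎

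**Proof of Theorem A.** The object ⟦SST_n⟧ carries a generic n-truncated semisimplicial object. Every κ₀-small such object in a slice of 𝒳_n is a pullback of it: choose a Reedy fibrant presentation and classify its matching maps successively.

Since 𝓔_n is a slice of 𝒳_n, Proposition 5.2 shows that ⟦SST_n⟧ has nontrivial monodromy.

Closed terms as in the theorem would exhibit |⟦SST_n⟧| as an equivariant quotient of an invariant subset of |⟦A⟧|. By Proposition 5.1, this is possible for only finitely many n.

For the statement about mere existence, let 𝒴_n be the Artin gluing of the global sections functor Γ : 𝒳_n → 𝒮. Its objects are triples (S, W, S → ΓW). It is an ∞-topos, and 𝒳_n is its slice over (∅, 1). Its global sections functor sends such a triple to S, so it preserves effective epimorphisms.

Take **M**_n to be the corresponding slice of a topos model of 𝒴_n, enlarging the κ_i if necessary. A closed HoTT proof of mere existence now yields a global element in 𝒴_n, and hence in 𝒳_n. The same monodromy argument applies. ∎

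**Proof of Theorem C.** Suppose ⟦A⟧ were such a classifier in every 𝒳_n. The appropriate object of Proposition 2.5 would then occur as a fibre of its generic family. For simplicial objects we use the complete Segal example. By Proposition 5.2, ⟦A⟧ would have nontrivial monodromy for every n. This contradicts Proposition 5.1. ∎
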